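# On the law of the counting function of the Sine$_\beta$ process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N(\lambda)$ be the number of points of the Sine$_\beta$ process in an interval of length $\lambda\ge1$. For every $\beta>0$ we obtain the asymptotics of $\mathbb P(N(\lambda)=n)$, with relative error $o(1)$ and explicit constants, as $\lambda+n\to\infty$ in an arbitrary manner. This turns the Coulomb fluid predictions of Dyson and of Fogler and Shklovskii into exact asymptotics. The formulas cover the whole range from an empty interval to extreme overcrowding. As an application, we obtain the large gap asymptotics of the thinned process uniformly in the thinning parameter, with a theta function describing the transition. The proof is based on a diffusion and uses no determinantal structure.

## 1 Introduction

A few point processes describe the local eigenvalue statistics of large random matrices. For complex Hermitian matrices these are the sine, Airy and Pearcey processes, which appear in the bulk, at an edge and at a cusp. The sine process is the member $\beta=2$ of the family Sine$_\beta$, $\beta>0$. To define this family, take $k$ angles with joint density proportional to
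$$\prod_{i<j}|e^{\mathrm i\xi_i}-e^{\mathrm i\xi_j}|^\beta,$$
the circular $\beta$-ensemble, and multiply them by $k$. As $k\to\infty$ they converge to a stationary process of intensity $1/2\pi$, which is also the bulk limit of the Gaussian $\beta$-ensemble [KS, Na, VV1, VV3]. We write $N(\lambda)$ for its number of points in $[0,\lambda]$.

Suppose that each point is kept independently with probability $\gamma$, an operation brought into random matrix theory by Bohigas and Pato [BP]. The interval is then empty with probability
$$\mathcal E(\lambda;\gamma)=\mathbb E\,(1-\gamma)^{N(\lambda)}.\tag{1.1}$$
For a determinantal process, the analogous quantity is a Fredholm determinant $\det(I-\gamma K)$. Dai, Xu and Zhang [DXZ2] found its large gap asymptotics for the Pearcey process with $\gamma<1$ fixed, including the constant. The answer is very different from the one for $\gamma=1$ [DXZ1], and they left the transition between the two open. For the sine process, the case of fixed $\gamma<1$ goes back to [BW, BB], and the constant for $\gamma=1$ to [Kr, Eh1]. The transition was analysed by Riemann–Hilbert methods in [BDIK]; see also [Az].

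These problems are parts of a single question. A fixed $\gamma<1$ probes values of $N(\lambda)$ within $O(\ln\lambda)$ of the mean, $\gamma=1$ probes the value $0$, and the transition probes the values in between. What one wants to know is therefore $\mathbb P(N(\lambda)=n)$ for all $n$.

Dyson [Dy] and Fogler and Shklovskii [FS] studied this question for general $\beta$ by a Coulomb fluid approximation; see [Fo] for a review. The closest rigorous results are the following. Valkó and Virág [VV2] proved that
$$\mathbb P(N(\lambda)=0)=(\kappa_\beta+o(1))\,H_0(\lambda),\qquad H_0(\lambda)=\lambda^{\frac14(\frac\beta2+\frac2\beta-3)}e^{-\frac{\beta}{64}\lambda^2+(\frac\beta8-\frac14)\lambda},\tag{1.2}$$
with an undetermined constant $\kappa_\beta>0$. A central limit theorem was proved in [KVV]. Holcomb and Valkó obtained a large deviation principle for $N(\lambda)/\lambda$ at speed $\lambda^2$ [HV1], and the leading term $-\frac\beta2n^2\ln n$ of the logarithm of the overcrowding probability [HV2]. Recent work includes a local law for Sine$_\beta$ [BSZ] and Fisher–Hartwig asymptotics for the circular $\beta$-ensemble [CMNN]. For general $\beta$ and $n$ a fixed atypical multiple of $\lambda$, we know of no result beyond the term of order $\lambda^2$ in the exponent.

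In this paper we determine $\mathbb P(N(\lambda)=n)$ up to a factor $1+o(1)$, for all $n$ and all $\beta$. The transition for (1.1) follows. We treat the bulk only, and make no claim about the Pearcey process itself.

## 2 Statement of results

The parameter $\beta>0$ is fixed, and we put
$$b=\frac\beta2,\qquad \varepsilon=\frac4\beta,\qquad q=b+\frac1b .$$
Limits are taken along arbitrary sequences of the parameters, which is equivalent to uniformity.

### 2.1 Special functions and a local limit theorem

Let $K(m)$ and $E(m)$ be the complete elliptic integrals with parameter $m<1$, and let $m_1=1-m$. Put $\widetilde K(m)=K(m_1)$ for $0<m<1$ and $\widetilde K(m)=m_1^{-1/2}K(1/m_1)$ for $m<0$. The latter is the real part of the analytic continuation of the former. Define
$$f(m)=E-m_1K=\frac12\int_0^mK,\qquad \tilde f(m)=\frac12\int_m^1\widetilde K .\tag{2.1}$$
On $(-\infty,1)$, $f$ increases from $-\infty$ to $1$ and $\tilde f$ decreases from $+\infty$ to $0$. We have $f(0)=0$ and $\tilde f(0)=1$.

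We also need the double zeta function $\zeta_\beta(s)=\sum_{i\ge1,\,j\ge0}(i+bj)^{-s}$, continued analytically, and
$$z_\beta=\zeta_\beta'(0),\qquad G_\beta(\nu)=\lim_{k\to\infty}k^{-\nu^2/b}\prod_{j=0}^{k-1}\frac{\Gamma(1+bj)^2}{\Gamma(1+bj+\mathrm i\nu)\Gamma(1+bj-\mathrm i\nu)} .\tag{2.2}$$
For $\beta=2$ these are $\zeta'(-1)$ and $G(1+\mathrm i\nu)G(1-\mathrm i\nu)$, where $G$ is the Barnes function.

For $r>0$ and $\nu>-r/(2\pi\varepsilon)$, define $m=m(r,\nu)$ by
$$f(m)=-2\pi\varepsilon\nu/r,\tag{2.3}$$
and set
$$\Psi(r,\nu)=-\frac{\beta r^2}{64}\Big(m+\frac4\pi f\tilde f\Big)+\Lambda(\nu),\qquad \Lambda(\nu)=2\ln G_\beta(\nu)+\varepsilon\nu^2\Big(\ln\frac{|\nu|}b-\frac32\Big),\tag{2.4}$$
$$\Xi(m)=-\frac12\ln\frac{2K}\pi-\Big(\frac q3-1\Big)\ln\frac{4f}{\pi m}-\frac q{24}\ln m_1 .\tag{2.5}$$
The singularities of the two terms of $\Psi$ at $\nu=0$ cancel; see (4.3). The large parameter of the problem is
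$$M=\frac{r\,m_1}{\sqrt{1+m_1}}\asymp r\tilde f(m).$$
We call a sequence of pairs $(r,\nu)$ *admissible* if $M\to\infty$ and $|\ln m_1|=O(\ln M)$.

**Theorem 2.1.** *Let $(\lambda,\nu)$ be admissible. Evaluate $\Psi$ and $\Xi$ at this pair, and put $\sigma^2=\partial_\nu^2\Psi$. Then, uniformly in $n\in\mathbb Z$,*
$$\mathbb P(N(\lambda)=n)\,e^{2\pi\nu n}=\frac{\sqrt{2\pi}}\sigma\,e^{\Psi+\Xi}\left[\exp\Big(-\frac{(2\pi n-\partial_\nu\Psi)^2}{2\sigma^2}\Big)+o(1)\right].\tag{2.6}$$

The variance $\sigma^2$ may tend to infinity, stay bounded, or tend to zero.

### 2.2 The law of the counting function

Our main result is the following.

**Theorem 2.2.** *Let $\beta>0$, $\lambda\ge1$, and let $n\ge0$ be an integer.*

**(a)** *Suppose that $n\to\infty$ and $|2\pi n-\lambda|/\ln(2\lambda)\to\infty$. Put $n_*=n\pm(\frac12-\frac1\beta)$, with the upper sign if $2\pi n<\lambda$ and the lower sign otherwise. Define $m$ by $\lambda\tilde f(m)=2\pi n_*$. Then*
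$$\mathbb P(N(\lambda)=n)\sim e^{4z_\beta}\sqrt{\frac{\pi\beta}{8\widetilde K(m)}}\;\frac{(\beta\lambda|m|/32)^{\frac q3-1}}{(1-m)^{\frac q{24}}}\,\exp\Big\{-\frac{\beta\lambda^2}{64}\Big(m-\frac4\pi f(m)\tilde f(m)\Big)\Big\}.\tag{2.7}$$

**(b)** *Suppose that $\lambda\to\infty$ and that $\nu=\beta(2\pi n-\lambda)/(8\ln\lambda)$ stays bounded. Then*
$$\mathbb P(N(\lambda)=n)\sim G_\beta(\nu)^2\sqrt{\frac{\pi\beta}{4\ln\lambda}}\,\exp\Big\{-\frac{\beta(2\pi n-\lambda)^2}{16\ln\lambda}\Big\}.\tag{2.8}$$

**(c)** *Suppose that $\lambda\to\infty$ and $n\le\lambda^{1/4}$. Then*
$$\mathbb P(N(\lambda)=n)\sim p_n(\lambda):=\kappa_\beta H_0(\lambda)\prod_{j=1}^n\frac{\Gamma(bj)\,e^{\beta\lambda/4}}{\sqrt{2\pi}\,(\beta\lambda)^{bj-\frac12}},\qquad \kappa_\beta=2^{\frac{15}4-\frac{19q}{12}}\,b^{\frac{q-3}4}\,e^{3z_\beta}.\tag{2.9}$$

Every sequence with $\lambda+n\to\infty$ has a subsequence in one of the three cases, so the description is complete. Part (a) includes the regime where $\lambda$ is fixed and $n\to\infty$. To leading order, the exponential in (2.7) gives the rate function of [HV1], and the powers of $\lambda$ in (2.9) are those of the conjecture recorded in [Fo, §2.3].

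An expression for $\kappa_\beta$ through the double gamma function was conjectured in [Fo]. Formula (2.9) gives
$$\kappa_1=2^{13/24}e^{\frac32\zeta'(-1)},\qquad\kappa_2=2^{7/12}e^{3\zeta'(-1)},\qquad\kappa_4=2^{-13/12}e^{\frac32\zeta'(-1)},$$
in agreement with [Kr, Eh1, Eh2].

### 2.3 Applications

We now describe (1.1) for all $\gamma\le1$. Write $1-\gamma=e^{-v}$ and $\nu=-v/2\pi$.

**Corollary 2.3.** *As $\lambda\to\infty$, we have, uniformly for $-\infty<v\le\frac\beta4\lambda-\lambda^{1/5}$,*
$$\mathcal E(\lambda;\gamma)\sim e^{\Psi+\Xi}\sum_{k\in\mathbb Z}e^{\mathrm ik\,\partial_\nu\Psi-k^2\sigma^2/2}.\tag{2.10}$$
*Uniformly for $\frac\beta4\lambda-\lambda^{1/5}\le v\le+\infty$, we have $\mathcal E(\lambda;\gamma)\sim\sum_{0\le n\le\lambda^{1/4}}(1-\gamma)^np_n(\lambda)$.*

For bounded $v$, (2.10) reduces to $G_\beta(\nu)^2e^{\nu\lambda}\lambda^{\varepsilon\nu^2}$. This is the counterpart of the formula in [DXZ2] and is a Fisher–Hartwig asymptotic of the kind studied in [CMNN]. For $v\to+\infty$, with $f(m)=4v/(\beta\lambda)$, Lemma A.1 turns (2.10) into
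$$e^{4z_\beta}\sqrt{\frac\pi{2K}}\,\frac{(\beta\lambda m/32)^{\frac q3-1}}{m_1^{q/24}}\,e^{-\frac{\beta\lambda^2}{64}(m+\frac4\pi f\tilde f)+(\frac12-\frac1\beta)v}\sum_{k\in\mathbb Z}e^{\mathrm ik(\lambda\tilde f-\pi+\frac{2\pi}\beta)-\frac{4\pi\widetilde K}{\beta K}k^2}.$$
The theta function arises from a discrete Gaussian law, as it does for multi-cut ensembles [BDE, BG].

*Proof.* In the first range $(\lambda,\nu)$ is admissible, by (4.2). Put $x_n=(2\pi n-\partial_\nu\Psi)/\sigma$. Fix $X\ge2\pi$ and let $X'=X(1+1/\sigma)$.

If $|x_n|\le X'$, we apply Theorem 2.1 at $\nu+x_n/\sigma$. By Lemma 4.3(ii) below,
$$\mathbb P(N(\lambda)=n)e^{2\pi\nu n}\sim\sqrt{2\pi}\,\sigma^{-1}e^{\Psi+\Xi-x_n^2/2}.$$
If $|x_n|>X'$, we apply it at $\nu\pm X'/\sigma$ and bound the left side by $C\sigma^{-1}e^{\Psi+\Xi+X'^2/2-X'|x_n|}$. Since $\sum_ne^{-x_n^2/2}\ge c(1+\sigma)e^{-\pi^2/2\sigma^2}$, these terms have relative weight $O(e^{-X^2/2})$. Letting $X\to\infty$ and using Poisson summation gives (2.10).

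In the second range, let $n_1=\lfloor\lambda^{1/4}\rfloor$, and let $\nu_1$ be the tilt used for $n_1$ in Section 7.2. By Theorem 2.1,
$$\mathbb P(N(\lambda)=n)e^{2\pi\nu_1n}\le2\,\mathbb P(N(\lambda)=n_1)e^{2\pi\nu_1n_1}\quad\text{for all }n.$$
Moreover $-2\pi\nu_1\le\frac\beta4\lambda-c\lambda^{1/4}$, so $v+2\pi\nu_1\to\infty$. The terms $n>n_1$ are therefore negligible, and (2.9) applies to the others. ∎

The paper is organized as follows. Section 3 expresses the law of $N(\lambda)$ through a diffusion. Section 4 constructs an approximate solution of its backward equation and an approximately invariant density. Section 5 shows that the error is governed by a conserved integral, and evaluates that integral. Intervals with few points are treated in Section 6, and the theorems are proved in Section 7.

The use of Girsanov transformations for this diffusion is due to [VV2], and the leading term of our tilt is that of [HV1]. Combining a tilt with a local limit theorem is the classical method of Cramér and of Bahadur and Ranga Rao.

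## 3 A diffusion formulation

For $r>0$ and $\alpha\in\mathbb R$, let $\mathbb P_{r,\alpha}$ be the law of the solution of
$$\mathrm d\alpha_t=r_t\,\mathrm dt+2\sqrt\varepsilon\,\sin(\alpha_t/2)\,\mathrm dW_t,\qquad r_t=re^{-t},\quad\alpha_0=\alpha .\tag{3.1}$$
The generator of $(r_t,\alpha_t)$ is
$$\mathcal L=-D+r\partial_\alpha+\varepsilon A\,\partial_\alpha^2,\qquad D=r\partial_r,\quad A=1-\cos\alpha .$$
Until Section 6, a prime on a function of $\alpha$ denotes $\partial_\alpha$.

After a linear change of time, (3.1) is the stochastic sine equation of [VV1]; see also [HV1, §2]. We use the following facts from these papers.

- Solutions driven by the same $W$ stay ordered.
- A multiple of $2\pi$ can be crossed only once, and only upwards.
- The limit $\alpha_\infty$ exists and lies in $2\pi\mathbb Z$.
- Under $\mathbb P_{\lambda,0}$, the variable $\alpha_\infty/2\pi$ has the law of $N(\lambda)$.

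Define
$$h(r,\alpha)=\mathbb P_{r,\alpha}(\alpha_\infty=0),\qquad u(r,\alpha)=\mathbb E_{r,\alpha}e^{\nu\alpha_\infty}=\sum_{j\in\mathbb Z}e^{2\pi\nu j}h(r,\alpha-2\pi j).\tag{3.2}$$
Then $h(\lambda,-2\pi n)=\mathbb P(N(\lambda)=n)$, and $u$ is monotone in $\alpha$.

The function $u$ is finite. Indeed, the coefficients of (3.1) are bounded, so $\alpha_t$ has all exponential moments for each finite $t$. Once $r_t\le r_1$, each passage from one multiple of $2\pi$ to the next has conditional probability at most $r_1/2\pi$, by optional stopping. Here $r_1$ can be taken arbitrarily small.

Let $S(r,\alpha)$ be smooth, with $S(r,\alpha+2\pi)=S(r,\alpha)+2\pi\nu$. Put
$$R=e^{-S}\mathcal Le^S=-DS+rS'+\varepsilon A(S'^2+S''),\qquad B=r+2\varepsilon AS' .\tag{3.3}$$
The *tilted diffusion* has generator $\mathcal G=-D+B\partial_\alpha+\varepsilon A\partial_\alpha^2$. For $r'<r$, let $Q_{r,r'}$ be its transition operator from $r$ to $r'$.

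Both $h(r_t,\alpha_t)$ and $u(r_t,\alpha_t)$ are martingales. The density of the tilted law is $\exp(S(r_t,\alpha_t)-S(r,\alpha)-\int_0^tR)$, by Girsanov's theorem. Hence both $g=he^{-S}$ and $g=ue^{-S}$ satisfy
$$e^{-\delta}\,Q_{r,r'}g(r',\cdot)\le g(r,\cdot)\le e^{\delta}\,Q_{r,r'}g(r',\cdot)\qquad\text{if}\quad\int_{r'}^r\sup_\alpha|R|\,\frac{\mathrm dr}r\le\delta .\tag{3.4}$$

## 4 An approximate solution and its adjoint

We first record some properties of $\Psi$. Legendre's relation reads $K\tilde f+\widetilde Kf=\pi/2$, and (2.3) gives $\partial_\nu m=-4\pi\varepsilon/(rK)$. Therefore
$$D\Psi=-\frac{mr^2}{8\varepsilon},\qquad\partial_\nu\Psi=r\tilde f+\Lambda'(\nu),\qquad\partial_\nu^2\Psi=2\pi\varepsilon\frac{\widetilde K}K+\Lambda''(\nu).\tag{4.1}$$
Near $m=0$ we have the standard expansions, with analytic remainders,
$$f=\frac{\pi m}4\Big(1+\frac m8+O(m^2)\Big),\qquad\tilde f=1-\frac f\pi\ln\frac{16}{|m|}-\frac m4+O(m^2).\tag{4.2}$$
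They also describe the limit $m\to1$, since $\tilde f(m)=f(m_1)$ for $0<m<1$. Substituting them in (2.4) gives
$$\Psi=r\nu+\varepsilon\nu^2\ln r+2\ln G_\beta(\nu)+r^2\,O\big((\nu/r)^3\big),\tag{4.3}$$
where the last factor is an analytic function of $\nu/r$.

### 4.1 Construction

Put
$$x=\frac\alpha2,\qquad w=\sqrt{1-m\sin^2x},\qquad t=\int_0^x\frac{\mathrm dx}w,\qquad F=\frac fK .$$
In this section a dot denotes $\partial_t=2w\partial_\alpha$, and $\langle\cdot\rangle$ is the mean over $0\le t\le2K$. On functions of $(r,m,\alpha)$, the operator $D$ at fixed $\nu$ acts as $r\partial_r-2F\partial_m$.

We take
$$S=\Psi+\Xi+\frac1\varepsilon\Big(r\varphi_0+\varphi_1+\frac{\varphi_2}r\Big),\tag{4.4}$$
where the $\varphi_j(m,\alpha)$ vanish at $\alpha=0$. The terms of order $r^2$ in $R$ cancel if $\varphi_0'+A\varphi_0'^2=-m/8$. We choose the root $\varphi_0'=(w-1)/2A$, so that $1+2A\varphi_0'=w$. The terms of order $r$ and $1$ then cancel if
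$$w\varphi_1'=\varphi_0-2F\partial_m\varphi_0-\varepsilon A\varphi_0'',\tag{4.5}$$
$$w\varphi_2'=-2F\partial_m(\varphi_1+\varepsilon\Xi)-A(\varphi_1'^2+\varepsilon\varphi_1'').\tag{4.6}$$
What remains is
$$\varepsilon R=-D\frac{\varphi_2}r+A\Big(\frac{2\varphi_1'\varphi_2'+\varepsilon\varphi_2''}r+\frac{\varphi_2'^2}{r^2}\Big).\tag{4.7}$$

Let $Z=\int_0^t(m_1w^{-2}-E/K)\,\mathrm dt$, an odd periodic function. Differentiation shows that
$$\varphi_0=\tfrac12\big[(1-w)\cot x+\dot w/w-Z-Ft\big],\qquad\partial_m\varphi_0=-\tfrac14t,\qquad2A\varphi_0''=w'+(1-w)\cot x .$$
In particular, $\varphi_0$ increases by $-f=2\pi\varepsilon\nu/r$ over a period, and $\partial_\nu(r\varphi_0/\varepsilon)=\pi t/K$. Since $\dot w=-(1-w^2)\cot x$, equation (4.5) has the periodic solution
$$\varphi_1=\Omega(w)-\int_0^tZ\,\mathrm dt,\qquad\Omega(w)=(\varepsilon-1)\ln\frac{1+w}2+\Big(1-\frac\varepsilon2\Big)\ln w .\tag{4.8}$$
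The choice (2.5) of $\Xi$ is forced by the periodicity of $\varphi_2$.

**Lemma 4.1.** *The right side of (4.6) has mean zero. Hence $\varphi_2$ is $2\pi$-periodic.*

*Proof.* By analyticity in $m$ we may assume $0<m<1$. Then $w=\operatorname{dn}t$ and $Z=\partial_t\ln\vartheta$, where $\vartheta=\vartheta_3(\pi t/2K)$. We have $A=2(1-w^2)/m$ and $\partial_m\ln K=F/(2mm_1)$. After one integration by parts, the claim becomes
$$\Big\langle\frac{1-w^2}{2mw^2}\dot\varphi_1^2+\varepsilon\frac{1+w^2}{2mw^3}\dot w\dot\varphi_1+2F\partial_m\varphi_1\Big\rangle=\varepsilon\Big[\frac{F^2}{2mm_1}+\Big(\frac q3-1\Big)\Big(1-\frac{2F}m\Big)-\frac{qF}{12m_1}\Big].\tag{4.9}$$
We insert $\dot\varphi_1=\Omega_w\dot w-Z$ and split the left side into three parts.

The first part consists of the term in $Z^2$ and the $m$-derivative of $-\ln(\vartheta/\vartheta_3(0))$. At fixed $t/K$, the heat equation gives $\partial_m\ln\vartheta=-(\dot Z+Z^2)/(4mm_1)$. At fixed $\alpha$, we have $K\partial_m(t/K)=Z/(2mm_1)$. Hence, at fixed $\alpha$,
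$$\langle\partial_m\ln\vartheta\rangle=\frac{\langle Z^2\rangle}{4mm_1}.$$
Also $(1-w^2)/w^2=(\dot Z+F)/m_1$, so the terms in $\langle Z^2\rangle$ cancel. Since $\vartheta_3(0)^2=2K/\pi$, the first part equals $2F\partial_m\ln\vartheta_3(0)=F^2/(2mm_1)$.

Put $y_1=\varepsilon-1+w^{-1}$ and $y_2=\frac\varepsilon2(w+w^{-1})$, so that $(1-w^2)\Omega_w=y_1-y_2$. The second part is linear in $Z$ and equals
$$-\frac1m\Big\langle Z\dot w\,\frac{y_1}{w^2}\Big\rangle=-\frac1m\Big\langle\Big(\frac{m_1}{w^2}-F-m_1\Big)\Big(\frac{\varepsilon-1}w+\frac1{2w^2}\Big)\Big\rangle .$$
Since $\dot w^2=(1-w^2)(w^2-m_1)$, the third part is
$$\frac1m\Big\langle\frac12\Big(1-\frac{m_1}{w^2}\Big)(y_1^2-y_2^2)-F\,\frac{y_1-y_2}w\Big\rangle .$$
We evaluate these with
$$\langle w^2\rangle=m_1\langle w^{-2}\rangle=F+m_1,\qquad2m_1\langle w^{-3}\rangle=(1+m_1)\langle w^{-1}\rangle,\qquad3m_1\langle w^{-4}\rangle=2(1+m_1)\langle w^{-2}\rangle-1 .$$
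The last two identities express that $\partial_t^2w^{-1}$ and $\partial_t^2w^{-2}$ have mean zero. The odd powers of $w$ cancel, and the second and third parts add up to
$$(\varepsilon-1)\frac{F^2}{2mm_1}+\Big(\frac{4+\varepsilon^2}6-\varepsilon\Big)\Big(1-\frac{2F}m\Big)-\frac{4+\varepsilon^2}{24}\,\frac F{m_1}.$$
As $4+\varepsilon^2=2\varepsilon q$, this proves (4.9). ∎

### 4.2 Uniform estimates

From now on $S$ is given by (4.4). Constants $c,C$ may depend on $\beta$ and on the constant in the definition of admissibility.

**Proposition 4.2.** *Let $(r_0,\nu)$ be admissible, and let $M_0=M(r_0,\nu)$ and $\delta=(\ln M_0)^C/M_0$. Then $M(r,\nu)\ge cM_0$ for $r\ge r_0$. There is a positive $2\pi$-periodic function $\varpi(r,\alpha)$ of mean $1$ in $\alpha$, not depending on $r_0$, such that for $r\ge r_0$*
$$\partial_\nu S'=(1+O(\delta))\varpi,\quad\varpi\ge\frac c{\ln M_0},\quad\partial_\nu^2S=\partial_\nu^2\Psi+O(\delta),\quad|\partial_\nu\ln\varpi|+|\partial_\nu\Xi|\le\delta .\tag{4.10}$$
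*If $\widetilde R$ is defined by $D\varpi-(B\varpi)'+\varepsilon(A\varpi)''=\widetilde R\varpi$, then*
$$\int_{r_0}^\infty\sup_\alpha\big(|R|+|\partial_\nu R|+|\partial_\nu^2R|+|\widetilde R|\big)\frac{\mathrm dr}r\le\delta .\tag{4.11}$$

*Proof.* Put
$$\rho=\sqrt{1+m_1},\qquad L=1+|\ln m_1|,\qquad\mu=\rho^2/m_1,\qquad\ell=w/\rho\le1 .$$
Then $rw=\mu M\ell$, $K\asymp L/\rho$ and $\int_0^{2\pi}\mathrm d\alpha/\ell\asymp L$.

We write $U=\widetilde O(Y)$ if, for all $i,j,k\ge0$ and $0\le\alpha\le2\pi$,
$$|D^i\partial_\nu^j\partial_\alpha^kU|\le C_{ijk}L^{C_{ijk}}\mu^iM^{-j}\ell^{-k}\,Y .$$
These bounds multiply. They pass to $1/U$ when $|U|\ge cL^{-C}Y$. If $U=\widetilde O(Y/\ell)$ with $Y$ independent of $\alpha$, then $\int_0^\alpha U=\widetilde O(Y)$.

From $w^2=\cos^2x+m_1\sin^2x$ we obtain $m_1^j\ell^k|\partial_m^j\partial_\alpha^kw^2|\le Cw^2$. The operators $M\partial_\nu$ and $\mu^{-1}F\partial_m$ equal $m_1\partial_m$ multiplied by $-4\pi\varepsilon/(\rho K)$ and by $f/(\rho^2K)$, respectively. These factors, and all their derivatives under $m_1\partial_m$, are bounded by powers of $L$. It follows that
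$$w^{\pm1}=\widetilde O(w^{\pm1}),\quad K^{\pm1}=\widetilde O(\rho^{\mp1}),\quad E=\widetilde O(\rho),\quad A=\widetilde O(\mu\ell^2).$$
Since $f/m=\int_0^{\pi/2}w^{-1}\cos^2x\,\mathrm dx\ge c/\rho$, we get $\Xi=\widetilde O(1)$. Since $m_1/w^2\le\rho^2$, we get $Z=\widetilde O(\rho)$, and then $\varphi_1=\widetilde O(1)$ by (4.8). The right side of (4.6) is therefore $\widetilde O(\mu)$. By this and (4.7),
$$\varphi_2/r=\widetilde O(1/M),\qquad R=\widetilde O(\mu/M),\qquad B-rw=\widetilde O(\mu\ell).$$

For the adjoint equation, put
$$T[\varpi]=(rw-B)\varpi+\varepsilon(A\varpi)'+D\int_0^\alpha\varpi,$$
so that $\widetilde R\varpi=(T[\varpi]-rw\varpi)'$. The map $T$ sends $\widetilde O(Y/\ell)$ to $\widetilde O(\mu Y)$. We take $\varpi=\varpi_0+\varpi_1$, where
$$\varpi_0=\frac\pi{2Kw}\asymp\frac1{L\ell},\qquad\varpi_1=\frac{T[\varpi_0]+c(r,\nu)}{rw},$$
and $c(r,\nu)$ is chosen so that $\varpi_1$ has mean zero in $\alpha$. Then $\varpi_1=\widetilde O(1/M\ell)$ and $\widetilde R\varpi=T[\varpi_1]'$. Hence $|\widetilde R|\le CL^C\mu/M$. We also have
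$$\partial_\nu(S-\Psi)=\pi t/K+\widetilde O(1/M),\qquad(\pi t/K)'=\varpi_0 .$$

It remains to follow $L$ and $M$ as $r$ increases with $\nu$ fixed. Then $m$ moves monotonically to $0$, so $L$ decreases, and
$$M\asymp|\nu|m_1\quad(m\ge\tfrac12),\qquad M\asymp r\quad(|m|\le\tfrac12),\qquad M\asymp|\nu|/L\quad(m\le-\tfrac12).\tag{4.12}$$
This gives $M\ge cM_0$ and (4.10). For $|m|\le\frac12$ we have $\mu\asymp L\asymp1$. For $|m|\ge\frac12$ we have $\mu\,\mathrm dr/r=\mu|\mathrm dm|/(2|F|)\le CL\,|\mathrm dm|/m_1$. Integrating $L^C\mu/M$ over the three ranges in (4.12) gives (4.11). ∎

### 4.3 The variance

Write $V(r)=\partial_\nu^2\Psi(r,\nu)$. It increases with $r$, because (4.1) gives $DV=\partial_\nu(\pi r/2K)>0$.

**Lemma 4.3.** *Let $(\lambda,\nu)$ be admissible, $M=M(\lambda,\nu)$ and $\sigma^2=V(\lambda)$.*

*(i) We have $c/\ln M\le\sigma^2\le C\ln M$.*

*(ii) If $|x|\le X(1+1/\sigma)$ with $X$ fixed, then $(\lambda,\nu+x/\sigma)$ is admissible. At this point $\Psi$, $\partial_\nu\Psi$, $\partial_\nu^2\Psi$ and $\Xi$ take the values*
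$$\Psi+\frac x\sigma\partial_\nu\Psi+\frac{x^2}2+o(1),\qquad\partial_\nu\Psi+x\sigma+o(\sigma),\qquad\sigma^2(1+o(1)),\qquad\Xi+o(1).$$

*(iii) There is $r_-<\lambda$ such that $(r_-,\nu)$ is admissible, $M(r_-,\nu)\ge cM^{1/4}$ and $V(\lambda)-V(r_-)\ge c\sigma^2$.*

*Proof.* Suppose first that $|\nu|\le M^{1/2}$. By (4.12), $m\to0$ and $M\asymp\lambda$. By (4.3) and Lemma A.1,
$$V(r)=2\varepsilon\ln\frac r{1+|\nu|}+O(1)\quad(r\ge\lambda^{3/4}),\qquad\partial_\nu^3\Psi=O(1).$$
Thus $\sigma^2\asymp\ln M$, and all claims hold with $r_-=\lambda^{3/4}$.

Now suppose that $|\nu|>M^{1/2}$. By (4.1) and Lemma A.1, $V=2\pi\varepsilon\widetilde K/K+O(1/M)$. Recall that
$$\frac{\mathrm d}{\mathrm dm}\frac{\widetilde K}K=-\frac\pi{4mm_1K^2},$$
that $\widetilde K/K=\pi^{-1}\ln(16/|m|)+O(m)$ as $m\to0$, and that $\widetilde K/K=\pi/(|\ln m_1|+O(1))$ as $|\ln m_1|\to\infty$. This gives (i). It also gives $\partial_\nu^3\Psi=O(M^{-1/2})$, and (ii) follows because $|x|/\sigma=O(\ln M)$.

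For (iii), choose $r_-$ so that $|\ln m_1|$ is larger by $\frac14\ln M$ than it is at $\lambda$. By (4.12), $M(r_-,\nu)\ge cM^{1/4}$. Since $|\ln m_1|=O(\ln M)$, the ratio $\widetilde K/K$ decreases by at least a fixed fraction. ∎

## 5 Asymptotic analysis of the tilted diffusion

In this section $g=he^{-S}$ and $\theta=\partial_\nu S$. The function $\theta$ increases with $\alpha$, and $\theta(r,\alpha+2\pi)=\theta(r,\alpha)+2\pi$. All values of $r$ are at least some $r_0$ with $(r_0,\nu)$ admissible, and $\delta$ is as in Proposition 4.2.

### 5.1 A conserved integral

By (3.2) and periodicity,
$$I(r,\nu):=\int_{\mathbb R}g\,\varpi\,\mathrm d\alpha=\int_0^{2\pi}ue^{-S}\varpi\,\mathrm d\alpha\in(0,\infty).$$
Let $\phi\ge0$ be smooth and compactly supported. The coefficients of the tilted equation are smooth and periodic, so $Q_{r,r'}\phi$ is a classical solution of $\mathcal G(Q_{r,r'}\phi)=0$ that decays rapidly in $\alpha$. Integration by parts gives
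$$D\int\varpi\,Q_{r,r'}\phi\,\mathrm d\alpha=\int\widetilde R\,\varpi\,Q_{r,r'}\phi\,\mathrm d\alpha .$$
By (4.11), the ratio of $\int\varpi(r,\cdot)Q_{r,r'}\phi$ to $\int\varpi(r',\cdot)\phi$ lies between $e^{-\delta}$ and $e^\delta$. This comparison of measures extends to all Borel $\phi\ge0$. Together with (3.4), it shows that $I_\infty(\nu)=\lim_{r\to\infty}I(r,\nu)$ exists in $(0,\infty)$ and that
$$|\ln I(r,\nu)-\ln I_\infty(\nu)|\le2\delta .\tag{5.1}$$

### 5.2 A coupling

**Lemma 5.1.** *Let $r'<r$, $\Delta=V(r)-V(r')$ and $|\theta(r,\alpha_1)-\theta(r,\alpha_2)|\le y$. For bounded $\phi\ge0$,*
$$|Q_{r,r'}\phi(\alpha_1)-Q_{r,r'}\phi(\alpha_2)|\le C\Big(\frac{y+\delta}{\sqrt\Delta}+\frac\delta\Delta\Big)\sup\phi .$$

*Proof.* Differentiating (3.3) in $\nu$ gives
$$\mathcal G\theta=\partial_\nu R,\qquad\mathcal G\,\partial_\nu^2S=\partial_\nu^2R-2\varepsilon A\theta'^2 .\tag{5.2}$$
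Assume $\alpha_1>\alpha_2$, and run independent tilted diffusions from these points up to time $t_1=\ln(r/r')$. It suffices to bound the probability that they do not meet.

Let $Y_t$, with $Y_0=0$, be the martingale part of the difference of their $\theta$-values. By (4.11) and (5.2), the remaining part changes by at most $2\delta$. Put $y'=y+2\delta$, and let $\tau$ be the minimum of $t_1$ and the exit time of $Y$ from $(-y',\sqrt\Delta)$.

If $Y_\tau=-y'$, the diffusions have met. By optional stopping,
$$\mathbb P(Y_\tau=\sqrt\Delta)\le y'/\sqrt\Delta,\qquad\mathbb EY_\tau^2\le y'\sqrt\Delta .$$
The quadratic variation of $Y$ is the sum of $\int2\varepsilon A\theta'^2\,\mathrm dt$ along the two paths. The second identity in (5.2), together with (4.10) and (4.11), gives
$$\mathbb EY_\tau^2=2\,\mathbb E\big[V(r)-V(r_\tau)\big]+O(\delta)\ge2\Delta\,\mathbb P(\tau=t_1)-C\delta .$$
Adding the resulting bound on $\mathbb P(\tau=t_1)$ to that on $\mathbb P(Y_\tau=\sqrt\Delta)$ proves the lemma. ∎

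### 5.3 The value of the conserved integral

**Proposition 5.2.** *For every real $\nu$ we have $I_\infty(\nu)=2\pi$.*

*Proof.* **Step 1.** Fix $\nu$. By (3.4), the periodic function $ue^{-S}$ stays bounded as $r\to\infty$. Apply Lemma 5.1 with $r'=\sqrt r$ and $y=2\pi$. Since $\Delta\to\infty$, the oscillation of $ue^{-S}$ in $\alpha$ tends to zero, so $ue^{-S}\to I_\infty/2\pi$. Using (4.3) and $\Xi(0)=0$, we obtain
$$\lim_{r\to\infty}\frac{\mathbb Ee^{2\pi\nu N(r)}}{G_\beta(\nu)^2e^{\nu r}r^{\varepsilon\nu^2}}=\frac{I_\infty(\nu)}{2\pi}.\tag{5.3}$$

**Step 2.** We compute this limit from the circular ensemble, in the form given in [KS] and [LN, Proposition 1]. Let $a_0,a_1,\dots$ be independent rotation invariant points of the unit disc with $\mathbb P(|a_k|^2\ge x)=(1-x)^{b(k+1)}$. Define
$$\psi_0(\xi)=\xi,\qquad\psi_{k+1}(\xi)=\psi_k(\xi)+\xi-2\operatorname{Im}\log\big(1-a_ke^{\mathrm i\psi_k(\xi)}\big),\qquad\omega_k=\psi_k(\xi)-\psi_k(0).$$
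The number $N_k$ of angles in $(0,\xi]$ of the ensemble of size $k+1$ has the law of $\lfloor\omega_k/2\pi+U\rfloor$, where $U$ is independent and uniform on $(0,1)$.

Rotation invariance and Gauss's summation formula give
$$e_k(\nu):=\mathbb Ee^{\nu\psi_k(0)}=\prod_{j=1}^k\frac{\Gamma(1+bj)^2}{\Gamma(1+bj+\mathrm i\nu)\Gamma(1+bj-\mathrm i\nu)}\sim\frac{\pi\nu}{\sinh\pi\nu}\,G_\beta(\nu)\,k^{\varepsilon\nu^2/2}.\tag{5.4}$$
Put $X_k^\nu(\xi)=e^{\nu(\psi_k(\xi)-(k+1)\xi)}/e_k(\nu)$, and
$$\mathcal X_k=X_k^\nu(\xi)X_k^{-\nu}(0),\qquad z_k=\mathbb E\mathcal X_k,\qquad y_k^{(j)}=\mathbb E\,\mathcal X_ke^{\mathrm ij\omega_k},\qquad\bar z_k=\mathbb E|\mathcal X_k| .$$
For the moment we allow $\nu$ to be complex and close to the real axis.

The increment $\omega_{k+1}-\omega_k-\xi$ is $O(|a_k|)$. Given the past, it has mean zero, variance $2\varepsilon(1-\cos\omega_k)/k+O(k^{-2})$, and third and fourth moments $O(k^{-2})$. Hence
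$$z_{k+1}=z_k-\frac{\varepsilon\nu^2}{2k}\big(y_k^{(1)}+y_k^{(-1)}\big)+O\Big(\frac{\bar z_k}{k^2}\Big),\qquad y_{k+1}^{(j)}=e^{\mathrm ij\xi}y_k^{(j)}+O_j\Big(\frac{\bar z_k}k\Big).\tag{5.5}$$
Let $\xi'=|e^{\mathrm i\xi}-1|$. By (5.5), the corrected sequence
$$z_k+\frac{\varepsilon\nu^2}{2k}\sum_{j=\pm1}\frac{y_k^{(j)}}{e^{\mathrm ij\xi}-1}$$
has increments $O(\bar z_k/k^2\xi')$, and it differs from $z_k$ by $O(\bar z_k/k\xi')$.

For real $\nu$ we have $\bar z_k=z_k$. Thus $z_k$ has a positive limit $z_\infty$, and
$$z_k=z_\infty\big(1+O(1/k\xi')\big)\quad\text{when }k\xi'\text{ is large}.\tag{5.6}$$
For complex $\nu$, (5.4) and (5.6) give $\bar z_k=O(k^{\varepsilon(\operatorname{Im}\nu)^2})$. So $z_k$ converges locally uniformly for $0<\xi<2\pi$ and $\nu$ in a strip around the real axis. The limit is therefore continuous in $\xi$ and analytic in $\nu$.

We now use a result of Lambert and Najnudel [LN, Propositions 3 and 4]. There is a Gaussian field on the circle, measurable with respect to $(a_k)$ and with covariance $-\varepsilon\ln|e^{\mathrm i\xi_1}-e^{\mathrm i\xi_2}|$, which has the following property. If $\mathsf m^\nu$ is its multiplicative chaos with real parameter $\nu$, $\varepsilon\nu^2<2$, then for continuous $\phi$
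$$\int\phi X_k^\nu\,\mathrm d\xi=\mathbb E\Big[\int\phi\,\mathrm d\mathsf m^\nu\,\Big|\,a_0,\dots,a_{k-1}\Big].$$
When $\varepsilon\nu^2<1$ the chaos is square integrable, so these martingales converge in $L^2$. In that range $\mathbb E[\mathsf m^\nu\otimes\mathsf m^{-\nu}]$ has density $|e^{\mathrm i\xi_1}-e^{\mathrm i\xi_2}|^{\varepsilon\nu^2}$. Testing against functions with disjoint supports gives
$$z_\infty=|e^{\mathrm i\xi}-1|^{\varepsilon\nu^2}\tag{5.7}$$
for small $\nu$. By analyticity, (5.7) holds for all real $\nu$.

**Step 3.** Let $\nu$ be real. Averaging over $U$ gives $\mathbb Ee^{2\pi\nu N_k}=\mathbb E\,e^{\nu\omega_k}\chi(\omega_k)$. Here $e^{\nu\omega}\chi(\omega)$ is the piecewise linear function that agrees with $e^{\nu\omega}$ on $2\pi\mathbb Z$. The function $\chi$ is continuous and periodic, with mean $\bar\chi=(\sinh\pi\nu/\pi\nu)^2$.

Fix a large $\lambda$. By (5.4) and (5.7), as $\xi\to0$ with $\lambda\le k\xi\le2\lambda$,
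$$\frac{\mathbb Ee^{2\pi\nu N_k}}{G_\beta(\nu)^2e^{\nu k\xi}(k\xi)^{\varepsilon\nu^2}}\sim\frac{\mathbb E\,\mathcal X_k\chi(\omega_k)}{\bar\chi\,z_\infty}.\tag{5.8}$$
We average (5.8) over these $k$. Summing the second relation in (5.5) shows that the average of $y_k^{(j)}$ is $O_j(z_\infty/\lambda)$ for $j\ne0$. Approximate $\chi$ uniformly by trigonometric polynomials and use (5.6). It follows that the average of the right side tends to $1$ when first $\xi\to0$ and then $\lambda\to\infty$.

On the left, $N_k$ converges in law to $N(r)$ if $k\xi\to r$. Moreover $\mathbb Ee^{4\pi\nu N_k}$ is bounded, by (5.6) and (5.8) applied with $2\nu$. So as $\xi\to0$ the average converges to the mean over $r\in[\lambda,2\lambda]$ of the quotient in (5.3). Letting $\lambda\to\infty$ gives $I_\infty=2\pi$. ∎

### 5.4 Equicontinuity

**Proposition 5.3.** *If $(\lambda,\nu)$ is admissible, then, uniformly in $\alpha_1$ and $\alpha_2$,*
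$$\sigma\,|g(\lambda,\alpha_1)-g(\lambda,\alpha_2)|\le C\,\frac{|\theta(\lambda,\alpha_1)-\theta(\lambda,\alpha_2)|}\sigma+o(1).$$

*Proof.* Take $r_0=r_-$ from Lemma 4.3, so that $\delta\le M^{-1/5}$. For $r_-\le r\le\lambda$, let $\|g\|_r=\sup_\alpha g(r,\alpha)$. By (5.1) and Proposition 5.2, $I(r,\nu)\le7$.

We start with a rough bound. We have $h\le u$, and $u$ is monotone in $\alpha$. Also $|S'|\le M^C$ and $\varpi\ge c/\ln M$. Integrating $ue^{-S}\varpi$ over an interval of length $M^{-C}$ on the appropriate side of a given point gives
$$\|g\|_r\le M^{C}.\tag{5.9}$$

Next let $r'<r$ and $\Delta=V(r)-V(r')\ge(\ln M)^{-6}$. Apply Lemma 5.1 with $y=c\sqrt\Delta$ and $c$ small. By (3.4),
$$g(r,\alpha_1)\le2g(r,\alpha_2)+\tfrac12\|g\|_{r'}\quad\text{whenever}\quad|\theta(r,\alpha_1)-\theta(r,\alpha_2)|\le y .$$
By (4.10), these points $\alpha_2$ have $\varpi$-measure at least $y$. Averaging over them gives
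$$\|g\|_r\le\frac C{\sqrt\Delta}+\frac12\|g\|_{r'}.\tag{5.10}$$

Let $\Delta_0=V(\lambda)-V(r_-)\ge c\sigma^2$. Choose $\lambda>r_1>r_2>\dots>r_-$ with
$$V(\lambda)-V(r_1)=\frac{\Delta_0}2,\qquad V(r_j)-V(r_{j+1})=\frac{\Delta_0}{4j^2}.$$
Iterate (5.10) for $j\le J=\lceil(\ln M)^2\rceil$, which Lemma 4.3(i) permits. With (5.9), we get
$$\|g\|_{r_1}\le\frac C\sigma\sum_{j\ge1}j2^{-j}+2^{-J}M^C\le\frac{C'}\sigma .$$
One more application of (3.4) and Lemma 5.1, from $\lambda$ to $r_1$, proves the proposition. ∎

## 6 Asymptotic analysis for an interval with few points

When $n$ is smaller than every power of $\lambda$, the relevant pairs are no longer admissible. We use a comparison argument instead.

**Proposition 6.1.** *Let $\kappa_\beta$ be the constant in (1.2). The first formula in (2.9) holds uniformly for $0\le n\le\lambda^{1/30}$.*

*Proof.* We may assume $n\ge1$. Let $U(r,\alpha)=\mathbb P_{r,\alpha}(\alpha_\infty\le0)$, so that $U(\lambda,-2\pi n)=\mathbb P(N(\lambda)\le n)$. We construct barriers for $U$ on
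$$-2\pi n\le\alpha\le0,\qquad\lambda^{1/4}\le r\le\lambda .$$

**Construction.** Put $s=\beta r/8$, $s_0=\beta\lambda/8$, $\eta=\pm\lambda^{-1/20}$ and $\mathsf p_j=b(j-\eta)$. At the multiples of $2\pi$, set
$$H^\eta(r,-2\pi j)=H_j:=H_0(r)\,e^{\eta(s_0-s)}\prod_{i=1}^j\frac{\Gamma(\mathsf p_i)\,e^{2s}}{\sqrt{2\pi}\,(8s)^{\mathsf p_i-\frac12}}.\tag{6.1}$$
In the cell $-2\pi j<\alpha<-2\pi(j-1)$ we use the coordinate $X=\ln\tan\frac{\alpha+2\pi j}4\in\mathbb R$, and primes now denote $\partial_X$. For any function $\mathsf W(s,X)$,
$$e^{s\sinh X}\,b\mathcal L\big(e^{-s\sinh X}\mathsf W\big)=\mathsf W''+\tanh X\,\mathsf W'-s^2\cosh^2X\,\mathsf W+(b-2)s\sinh X\,\mathsf W-bD\mathsf W .\tag{6.2}$$

Write $\mathsf p=\mathsf p_j$, $k=2\mathsf p-1$ and $\zeta=\sqrt{8s}\sinh(X/2)$. Let $\varrho(X)=s^{-1/2}\varrho_0(s^{1/2}X)$, where $\varrho_0$ is smooth and $\varrho_0(x)=|x|$ for $|x|\ge1$. Define
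$$\mathsf J=\big(\cosh\tfrac X2\big)^{b-\frac12-\frac k2\operatorname{sgn}X}(\cosh X)^{-\frac12}e^{-\frac{b-2}2\varrho},\qquad\mathsf D(\zeta)=\frac{e^{-\zeta^2/4}}{\Gamma(\mathsf p)}\int_0^\infty t^{\mathsf p-1}e^{\zeta t-t^2/2}\,\mathrm dt .$$
Thus $\mathsf D(\zeta)$ is the parabolic cylinder function $D_{-\mathsf p}(-\zeta)$. In the cell we put
$$H^\eta=H_j\,\mathsf Y,\qquad\mathsf Y=2^{b-\frac32}(8s)^{\mathsf p/2}e^{-s(1+\sinh X)}\,\mathsf D(\zeta)\,\mathsf J .$$
This function is $C^1$ and piecewise smooth in $X$.

We have $\mathsf D\sim|\zeta|^{-\mathsf p}e^{-\zeta^2/4}$ as $\zeta\to-\infty$, and $\mathsf D\sim\sqrt{2\pi}\,\Gamma(\mathsf p)^{-1}\zeta^{\mathsf p-1}e^{\zeta^2/4}$ as $\zeta\to+\infty$. Hence $\mathsf Y\to1$ as $X\to-\infty$ and $\mathsf Y\to H_{j-1}/H_j$ as $X\to+\infty$. So $H^\eta$ is continuous in $\alpha$. The integral shows that these two approximations of $\mathsf D$ hold within a factor $e^{O(n^2)}$ for $|\zeta|\ge1$, and that $\ln\mathsf D=O(n^2)$ for $|\zeta|\le1$. Consequently
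$$|\ln\mathsf Y|\le C(s+n^2).\tag{6.3}$$

**The differential inequality.** Let $y=\partial_\zeta\ln\mathsf D$. It satisfies $\partial_\zeta y+y^2=\zeta^2/4+k/2$. We claim that
$$\Big|y-\frac{|\zeta|}2\Big|\le\frac{Cn}{1+|\zeta|}.\tag{6.4}$$
Indeed, $y+\zeta/2$ is the mean $\bar t$ of $t$ for the weight $t^{\mathsf p-1}e^{\zeta t-t^2/2}$. Integration by parts and Jensen's inequality give $\bar t(\bar t-\zeta)\le\mathsf p$. This proves (6.4) for $\zeta\le0$, and the upper bound for $\zeta\ge0$. Since $\bar t$ increases with $\mathsf p$, the lower bound follows from the large $\zeta$ expansion at the fixed value $\mathsf p=b/2$.

By (6.1),
$$bD(\ln H_j-s)=-s^2+(k+b\eta)s+O(n^2).$$
We insert $H^\eta$ in (6.2), using $\zeta'=\sqrt{2s}\cosh(X/2)$, $\zeta''=\zeta/4$ and $D\zeta=\zeta/2$. The result is
$$\frac{b\mathcal LH^\eta}{H^\eta}=-b\eta s+ks\sinh^2\frac X2+(b-2)s\sinh X-y\zeta'\Big(\frac k2\Big|\tanh\frac X2\Big|+(b-2)\varrho'\Big)+O(n^2+\sqrt s).$$
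By (6.4), $y\zeta'=s|\sinh X|+O(n\sqrt s)$. Also $\varrho'=\operatorname{sgn}X$ for $|X|\ge s^{-1/2}$. The second, third and fourth terms therefore cancel up to $O(n^2\sqrt s)$, and
$$\frac{\mathcal LH^\eta}{H^\eta}=-\eta s+O(n^2\sqrt s).$$
In our range, $n^2/\sqrt s=O(\lambda^{-7/120})=o(|\eta|)$. Hence $H^\eta(r_t,\alpha_t)$ is a bounded supermartingale for $\eta>0$ and a bounded submartingale for $\eta<0$. The ends of the cells contribute nothing, since $H^\eta$ is continuous and each end is visited at most once.

**Comparison.** Start the diffusion at $(\lambda,-2\pi n)$ and stop it when $\alpha_t=0$ or $r_t=\lambda^{1/4}$. On the first part of the boundary, (1.2) gives
$$\kappa_\beta H^\eta/U=(1+o(1))\,e^{\eta(s_0-s)}.$$
On the second part, (1.2) and monotonicity give $-C\lambda^{1/2}\le\ln U\le0$. There (6.1) and (6.3) give $\ln H^\eta=\eta s_0+O(\lambda^{1/2})$, with $|\eta|s_0\asymp\lambda^{19/20}$. Thus on the whole boundary
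$$(1-o(1))\,\kappa_\beta H^{-|\eta|}\le U\le(1+o(1))\,\kappa_\beta H^{|\eta|}.$$
By optional stopping, the same holds at $(\lambda,-2\pi n)$.

Replacing $\mathsf p_i$ by $bi$ in (6.1) changes the product by a factor $e^{O(n|\eta|\ln\lambda)}\to1$. Hence $\mathbb P(N(\lambda)\le n)\sim p_n(\lambda)$. Finally $p_{n-1}/p_n\to0$ uniformly, so $\mathbb P(N(\lambda)=n)\sim p_n(\lambda)$. ∎

## 7 Proofs of the main results

### 7.1 Proof of Theorem 2.1

Fix $x\in\mathbb R$ and let $\nu'=\nu+x/\sigma$. By (4.10) and Lemma 4.3, uniformly in $\alpha\in\mathbb R$,
$$S(\lambda,\alpha;\nu')=S(\lambda,\alpha;\nu)+\frac x\sigma\,\theta(\lambda,\alpha)+\frac{x^2}2+o(1),\qquad\varpi(\lambda,\alpha;\nu')\sim\theta'(\lambda,\alpha).$$
Use $Y=\theta(\lambda,\alpha)/\sigma$ as the variable of integration, and put $\hat g(Y)=\sigma g(\lambda,\alpha)/2\pi$. By (5.1) and Proposition 5.2, $I(\lambda,\nu')\to2\pi$. This says that
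$$\int_{\mathbb R}e^{-xY}\hat g(Y)\,\mathrm dY\to e^{x^2/2}\qquad\text{for every }x\in\mathbb R .$$
So $\hat g(Y)\,\mathrm dY$ converges weakly to the standard normal law.

By Proposition 5.3, $|\hat g(Y_1)-\hat g(Y_2)|\le C|Y_1-Y_2|+o(1)$. Comparing $\hat g$ with its averages over short intervals, we conclude that
$$\sup_Y\big|\hat g(Y)-(2\pi)^{-1/2}e^{-Y^2/2}\big|\to0 .$$
At $\alpha=-2\pi n$ we have
$$h=\mathbb P(N(\lambda)=n),\qquad S=\Psi+\Xi-2\pi\nu n,\qquad\theta=\partial_\nu\Psi-2\pi n+o(\sigma).$$
This gives (2.6). ∎

### 7.2 Proof of Theorem 2.2

**Part (b).** For bounded $\nu$, (4.3) gives $\partial_\nu\Psi=\lambda+2\varepsilon\nu\ln\lambda+O(1)$ and $\sigma^2=2\varepsilon\ln\lambda+O(1)$. For the stated $\nu$, therefore, $2\pi n-\partial_\nu\Psi=O(1)=o(\sigma)$. Substituting (4.3) in (2.6) gives (2.8).

**Part (a) for $n\ge\lambda^{1/30}$.** Take $m$ as in the statement and $\nu=-\lambda f(m)/(2\pi\varepsilon)$. Then $M\asymp n$ and $cn^{-30}\le m_1\le Cn^2$, so $(\lambda,\nu)$ is admissible.

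If $|m|\ge\frac12$, then $|\nu|\ge cM$ by (4.12). If $|m|\le\frac12$, then $|2\pi n_*-\lambda|\asymp|\nu|\ln(\lambda/|\nu|+2)$ by (4.2). In both cases $|\nu|\to\infty$. The sign of $\nu$ is that of $2\pi n-\lambda$.

By (4.1) and Lemma A.1,
$$\partial_\nu\Psi=2\pi n+O(1/|\nu|),\qquad\sigma^2\sim2\pi\varepsilon\widetilde K/K .$$
Hence the bracket in (2.6) tends to $1$. Since $2\pi\nu n_*=-\lambda^2f\tilde f/(2\pi\varepsilon)$, Lemma A.1 also gives
$$\Psi-2\pi\nu n=-\frac{\beta\lambda^2}{64}\Big(m-\frac4\pi f\tilde f\Big)+\Big(\frac q3-1\Big)\ln|\nu|+4z_\beta+o(1).$$
Now use (2.5) and the identity $|\nu|\,\pi m/4f=\beta\lambda|m|/32$. Then (2.6) becomes (2.7).

**Matching.** Let $n\to\infty$ with $n\le\lambda^{1/4}$, and put $y=n_*/\lambda$. By (4.2),
$$m_1=8y-8y^2+O(y^3),\qquad f(m)=1-2y\ln\frac2y-2y+O(y^2),\qquad\widetilde K\to\frac\pi2 .$$
The logarithm of the right side of (2.7) is therefore
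$$-\frac{\beta\lambda^2}{64}+\frac{\beta\lambda n_*}4+\frac{bn_*^2}2\Big(\ln\frac{n_*}{2\lambda}-\frac32\Big)+\Big(\frac q3-1\Big)\ln\frac{b\lambda}{16}-\frac q{24}\ln\frac{8n_*}\lambda+\frac12\ln\frac b2+4z_\beta+o(1).$$
On the other hand, $\sum_{j=1}^n(bj-\frac12)=\frac12bn_*^2-\frac18(q-2)$. By (A.2), $\ln p_n(\lambda)$ has the same first three terms, followed by
$$\ln\kappa_\beta+\frac{q-3}4\ln\lambda+\frac{q-2}8\ln(2b\lambda)-\frac q{24}\ln(bn_*)+\frac12\ln b+z_\beta+o(1).$$
The terms in $\ln\lambda$ and $\ln n_*$ agree. The two expressions differ by $o(1)$ exactly when $\kappa_\beta$ has the value given in (2.9).

For $n=\lfloor\lambda^{1/30}\rfloor+1$, formula (2.7) has been proved at $\lambda$. Choosing $\lambda=n^{30}$ with $n\to\infty$, both (2.7) and Proposition 6.1 apply. Hence $\kappa_\beta$ has the stated value. The matching then transfers (2.9) to $\lambda^{1/30}\le n\le\lambda^{1/4}$, and transfers (2.7) to $n\to\infty$ with $n\le\lambda^{1/30}$. This proves (c) and the rest of (a). ∎

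## Appendix A Asymptotics of the double gamma function

The following are forms of Barnes's Stirling formula. We include the derivation to fix the normalization.

**Lemma A.1.** *As $\nu\to\pm\infty$,*
$$\Lambda(\nu)=\pi\Big(1-\frac1b\Big)|\nu|+\Big(\frac q3-1\Big)\ln|\nu|+4z_\beta+O(\nu^{-2}),\tag{A.1}$$
*and this expansion may be differentiated any number of times. As $n\to\infty$, with $n_*=n+\frac12-\frac1\beta$,*
$$\sum_{j=1}^n\ln\frac{\Gamma(bj)}{\sqrt{2\pi}}=\frac{bn_*^2}2\Big(\ln(bn_*)-\frac32\Big)-\frac q{24}\ln(bn_*)+\frac12\ln b+z_\beta+o(1).\tag{A.2}$$

*Proof.* The function $\Lambda$ is even, so let $\nu>0$. Put
$$\mathsf k(t)=\frac1{(e^t-1)(1-e^{-bt})}=\frac1{bt^2}+\frac{b-1}{2bt}+\frac{q-3}{12}+O(t).$$
Malmstén's formula for $\ln\Gamma$ and Frullani's integral turn (2.2) into
$$\ln G_\beta(\nu)=\int_0^\infty\Big[2(1-\cos\nu t)\,\mathsf k(t)-\frac{\nu^2}be^{-bt}\Big]\frac{\mathrm dt}t .$$
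This is the value at $s=0$ of the analytic continuation, from $\operatorname{Re}s>2$, of
$$2\Gamma(s)\zeta_\beta(s)-2\int_0^\infty t^{s-1}\mathsf k(t)\cos\nu t\,\mathrm dt-\nu^2b^{-1-s}\Gamma(s).$$
Write the cosine as a sum of two exponentials and rotate the contours to $\arg t=\pm\pi/4$. Watson's lemma then applies, uniformly for $s$ near $0$ and $\nu$ in a sector around the positive axis. A term $t^j$ of $\mathsf k$ contributes $\Gamma(s+j)\cos\frac{\pi(s+j)}2\,\nu^{-s-j}$ to the integral. At $s=0$ we obtain
$$\ln G_\beta(\nu)=\frac{\nu^2}b\Big(\frac32-\ln\frac\nu b\Big)+\frac\pi2\Big(1-\frac1b\Big)\nu+\frac{q-3}6\ln\nu+2z_\beta+O(\nu^{-2}).$$
This is (A.1). Cauchy's estimates in the sector justify differentiation.

By Lerch's formula, the left side of (A.2) is the derivative at $s=0$ of
$$\zeta_\beta(s)+(b^{-s}-1)\zeta(s)-\frac1{\Gamma(s)}\int_0^\infty\frac{t^{s-1}e^{-bn_*t}}{4\sinh\frac t2\sinh\frac{bt}2}\,\mathrm dt .$$
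The reciprocal of the denominator is $\frac1{bt^2}-\frac q{24}+O(t^2)$, and Watson's lemma gives (A.2). ∎
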